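# OUTER ACTIONS OF A LOCALLY COMPACT AMENABLE GROUP ON APPROXIMATELY FINITE DIMENSIONAL FACTORS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Katayama–Takesaki classification of outer actions from countable amenable groups to all second countable locally compact amenable groups. We first show that strict outerness produces many almost invariant central sequences, by taking the square root of a Følner average of Choi elements. From this we derive the classification, together with the range of the invariants, on AFD factors of types II and III. The outerness condition involved is automatic for countable groups and cannot be omitted in general. In particular, an amenable group has exactly one strictly outer action on the AFD factor of type II₁ up to cocycle conjugacy, as conjectured by Houdayer and Marrakchi. This uniqueness characterizes amenability.

§0. Introduction
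§1. Strict Outerness and Choi Elements
§2. Model Construction
§3. The Asymptotic Fixed Point Algebra
§4. Outer Actions of a Locally Compact Amenable Group on an AFD Algebra of Type II
§5. Outer Actions of a Locally Compact Amenable Group on an AFD Factor of Type III

## §0. Introduction

Katayama and Takesaki proved that an outer action of a countable amenable group on an AFD factor is determined by its modulus, its modular part and its modular obstruction. The general theory is in [KtT1], and the type III$_\lambda$ case is [KtT2: Theorem 4.6]. Masuda gave another proof, valid for discrete groupoids [Ms]. Our purpose is to remove the discreteness of the group.

Even for genuine actions on the AFD factor $\mathcal R$ of type II₁ this was open. Uniqueness of the strictly outer action is known for discrete amenable groups [O], compact groups [MT1], amenable groups with a compact open subgroup [N2], and $\mathbb R$ [HM, MT2]. For abelian groups it is known under the Rokhlin property [Sh]. Houdayer and Marrakchi conjectured that, for every amenable group, strict outerness is equivalent to the Rokhlin property and determines the action [HM: Conjecture H].

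We prove this for all second countable groups (Corollaries 4.4 and 4.5), as the simplest case of a classification of outer actions on AFD algebras of type II$_\infty$ (Theorem 4.1). Passing to the core gives the main result, Theorem 5.3. It covers all AFD factors of type III, and for countable groups it reduces to the theorem of Katayama and Takesaki. We do not treat non-separable algebras, nor the bicentralizer conjecture of [HM] for non-AFD factors.

The main difficulty is that the central sequences supplied by outerness oscillate too fast along a continuous group. We overcome it in §1. Averaging a Choi element over the group makes it almost invariant, and concavity passes this to its square root. Strict outerness prevents the average from becoming trivial.

The other ingredients have precedents. Random sums and the comparison of projections in a relative commutant come from Haagerup [H]. Level projections come from Connes [C], and the perturbation in Lemma 4.3 from Sutherland [Su]. Lemma 4.2 is an abstract form of the intertwining argument of [EK]. The model in §2 adapts those of Jones for discrete groups [J1] and Wassermann for compact groups (see [N1]).

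Groups are second countable and locally compact. Von Neumann algebras, other than asymptotic ones, have separable preduals. Maps are Borel, and cohomology is that of Moore [Mo]. We write $dt$ for a left Haar measure on $G$, $\mu$ for an equivalent probability measure, and $\lambda$ for left translation. Automorphisms act on the standard form $L^2(\mathcal N)$ by their canonical unitaries.

## §1. Strict Outerness and Choi Elements

**Definition 1.1.** Let $\mathcal N$ be a von Neumann algebra with center $Z$. An *outer action* of $G$ is a Borel map $\alpha:G\to\operatorname{Aut}(\mathcal N)$, with $\alpha_1=\mathrm{id}$, which is multiplicative modulo $\operatorname{Int}(\mathcal N)$. A *system* $(\alpha,u)$ is an outer action with a normalized Borel choice of unitaries such that $\alpha_g\alpha_h=\operatorname{Ad}u(g,h)\,\alpha_{gh}$. Its *obstruction* is the $\mathcal U(Z)$-valued 3-cocycle
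$$c(g,h,k)=\alpha_g(u(h,k))u(g,hk)\{u(g,h)u(gh,k)\}^*.$$
The *perturbation* by a Borel map $v:G\to\mathcal U(\mathcal N)$ with $v_1=1$ is
$$\alpha^v_g=\operatorname{Ad}v_g\,\alpha_g,\qquad u^v(g,h)=v_g\alpha_g(v_h)u(g,h)v_{gh}^*.$$
It has the same obstruction. We call $\alpha$ and $\beta$ *outer conjugate* if $\beta_g\equiv\sigma\alpha_g\sigma^{-1}$ modulo $\operatorname{Int}(\mathcal N)$ for some automorphism $\sigma$ and all $g$.

For a Borel map $\gamma:G\to\operatorname{Aut}(\mathcal N)$, put $\pi_\gamma(x)=(\gamma_t(x))_t\in\mathcal N\otimes L^\infty(G)$. We call $\gamma$ *strictly outer* if
$$\pi_\gamma(\mathcal N)'\cap\big(\mathcal N\otimes B(L^2G)\big)=Z\otimes L^\infty(G).\tag{1.1}$$

This property is invariant under perturbation and conjugation. If $\delta$ is strictly outer on a factor, then $\gamma\otimes\delta$ is strictly outer for every $\gamma$. Indeed, commuting with $\pi_\delta$ already forces an operator into $\mathcal N\otimes L^\infty(G)$.

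For an action on a factor, (1.1) is the usual condition $\mathcal N'\cap(\mathcal N\rtimes G)=\mathbb C$. To see this, let $G$ act on the left side of (1.1) by $\gamma\otimes\operatorname{Ad}\lambda$. The fixed point algebra is isomorphic to $\mathcal N'\cap(\mathcal N\rtimes G)$. It generates the whole algebra together with the equivariant copy of $L^\infty(G)$, by the characterization of dual actions [NT: Chapter II].

We need a form of the Wigner–Yanase concavity; cf. [PW].

**Lemma 1.2.** *Let $\rho=\int\rho_t\,dt$ and $\rho'=\int\rho'_t\,dt$, where $\rho_t,\rho_t'\in\mathcal N_+$ have integrable norms. Then for $\zeta\in L^2(\mathcal N)$,*
$$\|\rho^{1/2}\zeta-\zeta\rho'^{1/2}\|^2\le\int\|\rho_t^{1/2}\zeta-\zeta\rho_t'^{1/2}\|^2dt.$$

*Proof.* Write $L$ and $R$ for left and right multiplication. Put $A=L(\rho)$, $A'=R(\rho')$ and $X=\int L(\rho_t^{1/2})R(\rho_t'^{1/2})dt$. The matrix $\begin{pmatrix}A&X\\X&A'\end{pmatrix}$ is positive, being an integral of positive matrices.

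After adding $\varepsilon$ to $A$ and $A'$, this gives $(A^{-1/2}XA^{-1/2})^2\le A^{-1}A'$. Taking square roots and letting $\varepsilon\to0$, we get $X\le(AA')^{1/2}$. Now expand both sides of the assertion. ∎

For a finite family $a=(a_i)$ in $\mathcal N$ and $\kappa\in\operatorname{Aut}(\mathcal N)$, set
$$D_a(\zeta,\kappa)^2=\sum_i\|a_i\zeta-\zeta\kappa(a_i)\|^2,\qquad D_a(\zeta)=D_a(\zeta,\mathrm{id}).$$

**Proposition 1.3.** *Let $\mathcal N=B^0\otimes S$ with a product trace, where $B^0$ is a type I factor, $S=\mathcal R\otimes Z$ and $Z$ is abelian. Put $B=B^0\otimes Z$. Let $\gamma$ be strictly outer, and let $f>0$ be a probability density on $G$. Let $E_t$ be the projection of $L^2(\mathcal N)$ onto $\gamma_t(L^2B)$.*

*There is a sequence of finite self-adjoint families $a=a^{(l)}$ with $\sum_ia_i^2=1$ and the following properties.*

i) *Suppose $\kappa\gamma_{g^{-1}t}=\operatorname{Ad}y_t\,\gamma_t$ for all $t$, with $y_t$ a Borel family of unitaries. Then for every $l$ and $\zeta$,*
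$$D_a(\zeta,\kappa)\le\|\lambda_gf-f\|_1^{1/2}\|\zeta\|+2\Big(\int f(t)\|(1-E_t)(\zeta y_t)\|^2dt\Big)^{1/2}.$$
*This applies in particular to $g=1$, $\kappa=\mathrm{id}$, $y_t=1$.*

ii) *For every unit vector $\xi$ and every $b\in\mathcal U(\mathcal N)$,*
$$\liminf_l\,2\big(D_a(\xi)+D_a(\xi b)\big)\ge\int f(t)\big(\|E_t\xi\|^2-\|E_t(\xi b)\|^2\big)dt.$$

*Proof.* Choose increasing subalgebras $S_l$ generating $S$, each the tensor product of an $m\times m$ matrix algebra and a finite dimensional subalgebra of $Z$. Let $e^k_{pq}$ be matrix units of $S_l$. Give $S_l^{op}$ the trace $\operatorname{Tr}_0$ equal to $1$ on minimal projections. The *Choi element*
$$\chi=\sum_{k,p,q}e^k_{pq}\otimes(e^k_{qp})^{op}\in\mathcal N\otimes S_l^{op}$$
is self-adjoint and satisfies $\chi^2=m\chi$. For $y\in S_l$ and every linear map $\Theta:S_l\to L^2(\mathcal N)$, we have
$$(\mathrm{id}\otimes\operatorname{Tr}_0)((1\otimes y^{op})\chi)=y,\qquad\|(\Theta\otimes\mathrm{id})(\chi^{1/2})\|^2=\int_{\mathcal U(S_l)}\|\Theta(w)\|^2dw.\tag{1.2}$$
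Set
$$\rho=\int f(t)(\gamma_t\otimes\mathrm{id})(\chi)\,dt,\qquad\eta=\rho^{1/2}=\sum_ia_i\otimes h_i,$$
where $(h_i)$ is a self-adjoint orthonormal basis of $S_l^{op}$. The $a_i$ are self-adjoint, and $\sum a_i^2=(\mathrm{id}\otimes\operatorname{Tr}_0)(\rho)=1$. Writing $\zeta$ for $\zeta\otimes1$, we have $D_a(\zeta,\kappa)=\|\eta\zeta-\zeta(\kappa\otimes\mathrm{id})(\eta)\|$.

i) We have $(\kappa\otimes\mathrm{id})(\rho)=\int f(g^{-1}t)(\operatorname{Ad}y_t\,\gamma_t\otimes\mathrm{id})(\chi)dt$. Lemma 1.2 and (1.2) give
$$D_a(\zeta,\kappa)^2\le\iint\big\|f(t)^{1/2}\gamma_t(w)\zeta-f(g^{-1}t)^{1/2}\zeta y_t\gamma_t(w)y_t^*\big\|^2dw\,dt.$$
The unitary $\gamma_t(w)$ commutes with the vectors of $\gamma_t(L^2B)$. So the norm in the integrand is at most
$$|f(t)^{1/2}-f(g^{-1}t)^{1/2}|\,\|\zeta\|+2f(t)^{1/2}\|(1-E_t)(\zeta y_t)\|.$$
Minkowski's inequality yields i).

ii) Let $\omega_\xi$ be the vector state of $\xi\eta$ for the left action of $\mathcal N\otimes S_l^{op}$. The unit vectors $\eta\xi$ and $\eta\xi b$ define the same state. Hence
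$$\|\omega_\xi-\omega_{\xi b}\|\le2\big(D_a(\xi)+D_a(\xi b)\big).\tag{1.3}$$
By (1.2),
$$\omega_\xi(x\otimes y^{op})=\int f(t)\langle x\xi\gamma_t(y),\xi\rangle dt.$$
Thus $\omega_\xi$ is the state of the constant function $\xi$ in the representation
$$(x\otimes y^{op})\Xi(t)=x\,\Xi(t)\gamma_t(y),\qquad\Xi\in L^2(G,f\,dt;L^2\mathcal N).$$
These representations increase with $l$. Let $\mathcal A$ be the von Neumann algebra they generate. By Kaplansky's theorem, the left side of (1.3) converges to the distance between the two vector states on $\mathcal A$.

The involution $\Xi(t)\mapsto\Xi(t)^*$ carries $\mathcal A'$ onto $\pi_\gamma(S)'\cap(\mathcal N\otimes B(L^2G))$. This algebra contains the type I factor $\pi_\gamma(B^0)$, whose relative commutant in it is $Z\otimes L^\infty(G)$ by (1.1). It is therefore generated by these two subalgebras. The projection $E=\int^\oplus E_t$ commutes with both of them and with the involution. Hence $E\in\mathcal A$, and evaluating the two states at $E$ proves ii). ∎

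**Lemma 1.4.** *For each $r>0$ there are constants $C,p>0$ with the following property. Let $a$ be a finite self-adjoint family with $\sum a_i^2=1$. Then there is a self-adjoint random element $X$, with finitely many values and $\|X\|\le C$, such that*
$$\mathbb E\|X\zeta-\zeta\kappa(X)\|^2\le D_a(\zeta,\kappa)^2\quad\text{for all }\zeta,\kappa.$$
*Moreover, if $\xi$ is a unit vector with $D_a(\xi)\ge r$, then $\|X\xi-\xi X\|\ge r/4$ with probability at least $p$.*

*Proof.* Let $H=\sum\varepsilon_ia_i$ with independent random signs. Then $\mathbb E\|H\zeta-\zeta\kappa(H)\|^2=D_a(\zeta,\kappa)^2$, and
$$\mathbb EH^4=2+\sum_{i,k}a_ia_ka_ia_k-2\sum_ia_i^4\le3.$$
Put $C=7/r$ and $X=h(H)$, where $h$ truncates to $[-C,C]$. The function $h$ is 1-Lipschitz, and $L(H)$ commutes with $R(\kappa(H))$. This gives the first inequality.

Since $(H-X)^2\le C^{-2}H^4$, we have
$$\big(\mathbb E\|X\xi-\xi X\|^2\big)^{1/2}\ge r-2\sqrt3/C\ge r/2.$$
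As $\|X\xi-\xi X\|\le2C$, we may take $p=3r^2/(64C^2)$. ∎

## §2. Model Construction

The existence of strictly outer actions on $\mathcal R$ is due to Vaes [V]. We record a convenient one.

**Lemma 2.1.** *Every $G$ has a strictly outer action $\delta$ on $\mathcal R$ such that $L^2(\mathcal R)\ominus\mathbb C$ is contained in a multiple of the regular representation.*

*Proof.* Let $\delta^0$ be the Bogoliubov action on the tracial Clifford algebra of $L^2_{\mathbb R}(G)\otimes\ell^2$, and let $\delta$ be its infinite tensor power. The assertion on the representation follows from Fell's absorption principle.

Write $x^{(k)}$ for $x$ in the $k$-th tensor factor. By the law of large numbers, the operators
$$\Xi(t)\mapsto\frac1n\sum_{k\le n}\delta_t(y^{(k)})\,\Xi(t)\,x^{(k)}$$
converge strongly to multiplication by $\tau(\delta^0_t(y)x)$. These functions generate $L^\infty(G)$, because $\delta^0$ is faithful. So every element of the left side of (1.1) is decomposable, and hence has scalar values. ∎

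**Lemma 2.2.** *If an amenable group $G$ acts non-singularly and essentially freely on $X$, then $H^n(G,\mathcal U(L^\infty X))$ is trivial for $n\ge2$.*

*Proof.* We use the cross-section theorem [FHM] and the hyperfiniteness theorem [CFW]; see also [KKR]. After discarding a null set, they give a Borel set $Y\subset X$ and a measure on $Y$ with two properties:

- the map $G\times Y\to X$ is countable-to-one and onto, and induces the measure class of $X$;
- the orbit relation on $Y$ is non-singular and hyperfinite.

Replacing $Y$ by $Y\times\mathbb N$, we may assume that this relation is generated by an aperiodic non-singular transformation $T$. Let $k(y)\in G$ carry the image of $y$ in $X$ to that of $Ty$.

The transformation $\tilde T(g,y)=(gk(y)^{-1},Ty)$ of $\Omega=G\times Y$ commutes with left translation. Its orbits are the fibers of $\Omega\to X$, so it is isomorphic to the shift on $X\times\mathbb Z$. We obtain an exact sequence of Polish $G$-modules
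$$1\to\mathcal U(L^\infty X)\to\mathcal U(L^\infty\Omega)\xrightarrow{\,F\mapsto(F\circ\tilde T)F^*\,}\mathcal U(L^\infty\Omega)\to1.$$
The induced module $\mathcal U(L^\infty(G\times Y))$ has trivial cohomology in positive degrees [Mo]. The long exact sequence gives the assertion. ∎

**Theorem 2.3.** *Let $\alpha^0$ be an action of an amenable group $G$ on a semifinite algebra $\mathcal N$ with center $Z$ and trace $\operatorname{Tr}$. Every normalized $c\in Z^3(G,\mathcal U(Z))$ is the obstruction of a strictly outer system $(\alpha,u)$ on $\mathcal N\otimes\mathcal R$ which acts on $Z$ and on $\operatorname{Tr}\otimes\tau$ as $\alpha^0\otimes\mathrm{id}$ does.*

*Proof.* Take an essentially free measure preserving action on a non-atomic probability space $Y_0$ [AEG]. Let $Y=Y_0^{\mathbb Z}$, with the diagonal action of $G$ and the shift $T$.

By Lemma 2.2, $c=\partial u$ for a normalized cochain $u$ with values in $\mathcal U(Z\otimes L^\infty Y)$. Since $c$ is $T$-invariant, $uT(u)^*$ is a 2-cocycle. By the same lemma it equals $\partial w$ for some $w$.

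Let $U$ be the unitary implementing $T$ in $(\mathcal N\otimes L^\infty Y)\rtimes_T\mathbb Z=\mathcal N\otimes\mathcal R$. Extend the diagonal action by $\alpha_g(U)=w_gU$. Then
$$\alpha_g\alpha_h(U)=u(g,h)T(u(g,h))^*w_{gh}U=u(g,h)\alpha_{gh}(U)u(g,h)^*.$$
So $(\alpha,u)$ is a system with obstruction $c$. Tensoring with $\delta$ makes it strictly outer. ∎

## §3. The Asymptotic Fixed Point Algebra

In this section and the next, $Z$ is an abelian von Neumann algebra and
$$\mathcal P=\mathcal R\otimes B(\ell^2)\otimes Z$$
carries a product trace. By [C], every AFD algebra of type II$_\infty$ with a trace has this form. Choose increasing matrix algebras $K_j$ generating $\mathcal R$, and put
$$B_j=K_j\otimes B(\ell^2)\otimes Z,\qquad S_j=B_j'\cap\mathcal P.$$
Fix a cyclic and separating positive unit vector $\zeta_0$, and extend it to a dense sequence $\zeta_0,\zeta_1,\dots$ in $L^2(\mathcal P)$.

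A bounded sequence $(x_n)$ is *centralizing* if $\|x_n\zeta-\zeta x_n\|\to0$ for all $\zeta\in L^2(\mathcal P)$. For a free ultrafilter $\omega$, the sequences centralizing along $\omega$, modulo null sequences, form the finite von Neumann algebra $\mathcal P_\omega$. It is of type II₁, since it contains $\mathcal R_\omega$. A centralizing sequence differs from a sequence in $S_j$ by a $*$-strongly null sequence, because $K_j\otimes B(\ell^2)$ is a type I factor.

Let $G$ be amenable and let $(\alpha,u)$ be a strictly outer system on $\mathcal P$. Let $v^n$ be perturbations such that
$$(\alpha^{v^n},u^{v^n})\to(\alpha,u)\quad\text{almost everywhere.}\tag{3.1}$$
On $\mathcal N=M_2(\mathcal P)$, with the normalized trace on $M_2$, consider the strictly outer systems
$$\gamma^n_g=\operatorname{Ad}\operatorname{diag}(v^n_g,1)\circ(\alpha_g\otimes\mathrm{id}),\qquad U^n=\operatorname{diag}(u^{v^n},u).$$
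Regard $L^2(\mathcal P)$ as the diagonal subspace of $L^2(\mathcal N)$. For $\zeta\in L^2(\mathcal P)$ we have, almost everywhere,
$$(\gamma^n_g)^{\pm1}\zeta\to\alpha_g^{\pm1}\zeta,\qquad\zeta U^n(g,h)\to\zeta u(g,h).\tag{3.2}$$
Set
$$\mathcal F=\Big\{x\in M_2(\mathcal P_\omega):\lim_\omega\int\|(\gamma^n_g(x_n)-x_n)\zeta_0\|^2d\mu(g)=0\Big\}.$$
Use (3.2) and approximate $g\mapsto\alpha_g^{-1}\zeta$ by simple functions. This shows that $x\mapsto(\pi_{\gamma^n}(x_n))_n$ is a normal homomorphism into $M_2((\mathcal P\otimes L^\infty G)_\omega)$. The set $\mathcal F$ is where it agrees with $x\mapsto x\otimes1$. So $\mathcal F$ is a von Neumann algebra, and it contains $e_{11}$ and $e_{22}$.

**Theorem 3.1.** *The relative commutant $\mathcal F'\cap M_2(\mathcal P_\omega)$ is the center of $M_2(\mathcal P_\omega)$.*

*Proof.* Suppose that a unitary $b$ in the relative commutant does not commute with a unitary $d\in M_2(\mathcal P_\omega)$. Represent both by sequences of unitaries. Put $\xi=\zeta_0$ and
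$$r=\tfrac14\lim_\omega\|\xi(b_n-d_nb_nd_n^*)\|^2>0.$$
We apply Proposition 1.3 to $\gamma^n$ with $B=B_j$. Write $E$ for the projection onto $L^2(B_j)$, and $E^n_t$ for the projection onto $\gamma_t^n(L^2B_j)$.

*Step 1.* For every $f$ and $j$,
$$\lim_\omega\int f(t)\|E^n_t(\xi b_n)\|^2dt\le1-r.\tag{3.3}$$

Pass to a subsequence along which $b_n$ and $d_n$ are centralizing, and along which the sequences in (3.3) and in the definition of $r$ converge to their ultralimits. Fix $t$ for which (3.2) holds. Let $\xi',b',d'$ be the images of $\xi,b_n,d_n$ under $(\gamma^n_t)^{-1}$. Then $\xi'$ converges to a vector of $L^2(\mathcal P)$, while $b'$ and $d'$ are centralizing.

Choose bounded $s_n\in M_2(S_j)$ with $d'-s_n\to0$ $*$-strongly. For $\vartheta=\xi'b'd'^*$, both $(d'-s_n)\vartheta$ and $\vartheta(d'-s_n)$ tend to $0$. Also $E(s_n\vartheta)=E(\vartheta s_n)$. Hence
$$E(d'\xi'b'd'^*)-E(\xi'b')\to0.$$
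It follows that
$$\limsup_n\|E^n_t(\xi b_n)\|^2\le\lim_n\tfrac14\|\xi b_n+d_n\xi b_nd_n^*\|^2=1-r.$$
Fatou's lemma gives (3.3).

*Step 2.* Fix $k$. By amenability, choose $f>0$ with $\int\|\lambda_gf-f\|_1d\mu(g)<1/(8k)$. By (3.2), as $n\to\infty$,
$$\iint f(t)\|(1-E_t^n)(\zeta U^n(g,g^{-1}t))\|^2dt\,d\mu(g)\to\iint f(t)\|(1-E)\alpha_t^{-1}(\zeta u(g,g^{-1}t))\|^2dt\,d\mu(g).$$
The right side tends to $0$ as $j\to\infty$. The same holds with $U^n$ and $u$ omitted.

By Proposition 1.3 i), we can therefore fix $j$ so that, for all large $n$, all the families $a$ attached to $\gamma^n$ satisfy
$$\sum_{i\le k}D_a(\zeta_i)^2+\int D_a(\zeta_0,\gamma^n_g)^2d\mu(g)<\frac1k,\tag{3.4}$$
$$D_a(\xi)\le\frac r{20},\qquad\int f(t)\|E^n_t\xi\|^2dt\ge1-\frac r2.$$
By (3.3) and Proposition 1.3 ii), for $\omega$-almost all $n$ one of these families also satisfies $D_a(\xi b_n)\ge r/6$.

*Step 3.* Apply Lemma 1.4 with the constant $r/6$, which is independent of $k$. Some value $x_n$ of the random element satisfies
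$$\|x_n\|\le C,\qquad\|x_n\xi b_n-\xi b_nx_n\|\ge r/24,$$
$$\sum_{i\le k}\|x_n\zeta_i-\zeta_ix_n\|^2+\int\|x_n\zeta_0-\zeta_0\gamma^n_g(x_n)\|^2d\mu(g)\le\frac1{pk}.$$
Let $k$ tend to infinity slowly along $\omega$. We obtain a self-adjoint $x\in\mathcal F$ with $xb\ne bx$, a contradiction. ∎

**Corollary 3.2.** i) *Under (3.1), there are unitaries $w_n\in\mathcal P$ such that, along $\omega$, $\operatorname{Ad}w_n\to\mathrm{id}$ and $v^n_g\alpha_g(w_n)w_n^*\to1$ in measure.*

ii) *There are unital embeddings $\varphi_j:K_j\to S_j$ such that $\alpha_g\varphi_j(y)-\varphi_j(y)\to0$ $*$-strongly in measure, for every $y\in\bigcup_iK_i$.*

*Proof.* i) The center of $\mathcal F$ commutes with $e_{12}+e_{21}$. So $e_{11}$ and $e_{22}$ have the same center-valued trace in $\mathcal F$, and are equivalent there. A partial isometry between them has the form $w\otimes e_{12}$ with $w\in\mathcal U(\mathcal P_\omega)$. Its membership in $\mathcal F$ says that $v^n_g\alpha_g(w_n)-w_n\to0$ in measure. Represent $w$ by unitaries.

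ii) Take $v^n=1$. Suppose $e\in\mathcal F$ is an abelian projection. Then $e\mathcal Fe$ is central in $eM_2(\mathcal P_\omega)e$. So this corner equals the relative commutant of $e\mathcal Fe$ in it, which is abelian by Theorem 3.1. Hence $e=0$.

Thus $e_{22}\mathcal Fe_{22}$ is of type II₁ and contains a unital copy of $K_j$. This copy lies in the tracial ultrapower of $S_j$, where it is unitarily conjugate to a constant copy. It therefore lifts to unital embeddings into $S_j$. A diagonal choice gives $\varphi_j$. ∎

## §4. Outer Actions of a Locally Compact Amenable Group on an AFD Algebra of Type II

Call a homomorphism between algebras such as $\mathcal P$ *special* if it is $Z$-linear and preserves the traces. Let $\operatorname{Aut}_0(\mathcal P)$ be the group of special automorphisms.

Put $\mathcal P_j=K_j\otimes M_j\otimes Z$, where $M_j$ is the upper left corner of $B(\ell^2)$. Any two special embeddings of $\mathcal P_j$ into $\mathcal P$ are unitarily conjugate, by comparison of projections. In particular, $\operatorname{Aut}_0(\mathcal P)=\overline{\operatorname{Int}}(\mathcal P)$.

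**Theorem 4.1.** *Let $G$ be amenable, and let $(\alpha,u)$ and $(\beta,u')$ be strictly outer systems on $\mathcal P$. Suppose that $\alpha_g\beta_g^{-1}\in\operatorname{Aut}_0(\mathcal P)$ for all $g$, and that the obstructions are equal. Then $(\beta,u')$ is a perturbation of $(\sigma\alpha\sigma^{-1},\sigma(u))$ for some $\sigma\in\operatorname{Aut}_0(\mathcal P)$.*

Let $L^0$ denote classes of Borel maps with the topology of convergence in measure. Put $\mathcal L=L^0(G,\mathcal U(\mathcal P))$, where we require $v_1=1$ if $G$ is discrete. The Polish group $\mathcal G=\mathcal L\rtimes\operatorname{Aut}_0(\mathcal P)$ acts continuously on
$$\mathcal X=L^0(G,\operatorname{Aut}\mathcal P)\times L^0(G^2,\mathcal U(\mathcal P))$$
by conjugation followed by perturbation. A system on an algebra specially isomorphic to $\mathcal P$ determines a $\mathcal G$-orbit.

Conjugation by $\operatorname{Ad}w$ is the perturbation by $w\alpha_g(w^*)$. So the $\mathcal G$-orbit and the $\mathcal L$-orbit of a system have the same closure.

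**Lemma 4.2.** *Let a Polish group $\mathcal G$ act continuously on a metric space, and let $x,y$ have the same orbit closure $Y$. Suppose that, for every neighborhood $V$ of $1$, the sets $\overline{Vx}$ and $\overline{Vy}$ are neighborhoods of $x$ and $y$ in $Y$. Then $y\in\mathcal Gx$.*

*Proof.* The hypothesis passes to all points of the two orbits. Fix a complete metric on $\mathcal G$. We choose $g_n,h_n\in\mathcal G$ and neighborhoods $V_n,W_n$ of $1$ so that $V_ng_n$, $V_ng_nx$, $W_nh_n$ and $W_nh_ny$ have diameter less than $2^{-n}$, and
$$h_ny\in\operatorname{int}\overline{V_ng_nx},\qquad g_{n+1}\in V_ng_n,$$
$$g_{n+1}x\in\operatorname{int}\overline{W_nh_ny},\qquad h_{n+1}\in W_nh_n.$$
Start with $g_0=1$, and use density to find $h_0$. Once $h_n$ and $W_n$ are chosen, the interior of $\overline{W_nh_ny}$ is a neighborhood of $h_ny$. It therefore meets $V_ng_nx$, which gives $g_{n+1}$. The choice of $h_{n+1}$ is symmetric. The limits $g$ and $h$ satisfy $gx=hy$. ∎

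**Lemma 4.3.** *Under the hypotheses of Theorem 4.1, $(\beta,u')$ lies in the orbit closure of $(\alpha,u)$.*

*Proof. Step 1.* We show that $(\alpha\otimes\mathrm{id}_{\mathcal R},u\otimes1)$ lies in this closure.

Take $\varphi_j$ from Corollary 3.2 ii). Unital copies of $K_j$ in $S_j$ are unitarily conjugate. So there are special isomorphisms $\sigma_j:\mathcal P\otimes\mathcal R\to\mathcal P$ with $\sigma_j(x\otimes y)=x\varphi_j(y)$ for $x\in B_j$ and $y\in K_j$. Then
$$\sigma_j(\zeta\otimes y)-\zeta\varphi_j(y)\to0\qquad\big(\zeta\in L^2(\mathcal P),\ y\in\textstyle\bigcup_iK_i\big).$$
Consequently $(\sigma_j^{-1}\alpha\sigma_j,\sigma_j^{-1}(u))\to(\alpha\otimes\mathrm{id},u\otimes1)$.

Tensoring with the identity of a type I factor does not change the orbit. Indeed, if $s$ is a unitary row of isometries in $\mathcal P$, then $\operatorname{Ad}s$ transports the amplified system to the perturbation by $s\alpha_g(s)^*$. It remains to approximate $(\beta,u')$ by the orbit of $(\alpha\otimes\mathrm{id}_{\mathcal D},u\otimes1)$, where $\mathcal D=\mathcal R\otimes B(L^2G)$.

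*Step 2.* Put $J_t=\alpha_t\beta_t^{-1}$ and
$$V_g(t)=J_t(u'(g,g^{-1}t))\,u(g,g^{-1}t)^*,\qquad W_g=V_g\,(1\otimes\lambda_g)\in\mathcal P\otimes B(L^2G).$$
From the definition of a system,
$$\operatorname{Ad}V_g(t)\circ\alpha_g=J_t\beta_gJ_{g^{-1}t}^{-1}.\tag{4.1}$$
Write $t=ghs$. Using (4.1), the equality of the obstructions, and the fact that $J_t$ fixes $Z$, we get
$$\begin{aligned}V_g(t)\alpha_g(V_h(hs))u(g,h)&=J_t\big(\beta_g(u'(h,s))u'(g,hs)\big)\,u(g,hs)^*\alpha_g(u(h,s))^*u(g,h)\\&=J_t(u'(g,h))\,V_{gh}(t).\end{aligned}$$
Thus the perturbation by $W$ has the 2-cochain $\pi_J(u'(g,h))$.

*Step 3.* Fix a probability density $f$. Let $O_k$ be compact neighborhoods shrinking to $1$. Let $q_{k,t}$ be the rank one projection onto $\mathbb C1_{tO_k}$, and put $\rho_k=\int f(t)q_{k,t}dt$. Define a projection of trace one by
$$e_k=\big(1_{(s,\infty)}(\rho_k)\big)_{0<s<1}\in L^\infty(0,1)\otimes B(L^2G)\subset\mathcal D.$$
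For every unitary $x\in B(L^2G)$, Connes' inequality [C: Lemma 1.2.6] and the Powers–Størmer inequality give
$$\|xe_kx^*-e_k\|_2^2\le2\|x\rho_kx^*-\rho_k\|_1^{1/2}.\tag{4.2}$$
For $x=\lambda_g$, the right side is at most $2\|\lambda_gf-f\|_1^{1/2}$. For $x=2\cdot1_A-1$ with $A\subset G$ Borel, it tends to $0$, because right translation is continuous on $L^1_{loc}(G)$.

View $e_k$ as a kernel in $L^2(G\times G;L^2\mathcal R)$, and put $d\nu_k=\|e_k(t,t')\|_2^2dt\,dt'$. Both marginals of $\nu_k$ have density $f*(1_{O_k}/|O_k|)$, which tends to $f$ in $L^1$. By (4.2), $\nu_k(A\times A^c)\to0$ for every $A$. Approximation by simple functions now gives
$$\int\|Y(t)-Y'(t')\|^2d\nu_k\to\int f(t)\|Y(t)-Y'(t)\|^2dt$$
for bounded Borel maps $Y,Y':G\to L^2(\mathcal P)$.

Apply this to $Y(t)=V_g(t)\alpha_g(\zeta)$ and $Y'(t)=\beta_g(\zeta)V_g(t)$. With (4.1) and (4.2), we find
$$\begin{aligned}\limsup_k\|&W_g(\alpha_g\zeta\otimes e_k)W_g^*-\beta_g\zeta\otimes e_k\|\\&\le\sqrt2\,\|\lambda_gf-f\|_1^{1/4}\|\zeta\|+\Big(\int f(t)\|J_t\beta_gJ_{g^{-1}t}^{-1}\zeta-\beta_g\zeta\|^2dt\Big)^{1/2}.\end{aligned}$$
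Similarly,
$$\lim_k\|(\pi_J(u'(g,h))-u'(g,h))(\zeta\otimes e_k)\|^2=\int f(t)\|(J_t(u'(g,h))-u'(g,h))\zeta\|^2dt.$$

*Step 4.* Fix finitely many vectors $\zeta$. First choose $f$ almost invariant. Since $J_t\in\overline{\operatorname{Int}}(\mathcal P)$, a Borel selection from a countable dense set of unitaries gives perturbations of $\alpha$ for which $J_t\to\mathrm{id}$ for all $t$. Replace $\alpha$ by one of these, far along the sequence, and then take $k$ large. The two errors in Step 3 become arbitrarily small in measure.

Finally, choose a special isomorphism $\sigma:\mathcal P\otimes\mathcal D\to\mathcal P$ with $\sigma(x\otimes e_k)=x$ for $x\in\mathcal P_j$. For every vector $\zeta'$,
$$\|\sigma(\zeta'\otimes e_k)-\zeta'\|\le2\operatorname{dist}(\zeta',L^2\mathcal P_j).$$
So for large $j$, $\sigma$ carries the perturbation by $W$ into any prescribed neighborhood of $(\beta,u')$. ∎

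*Proof of Theorem 4.1.* Let $x=(\alpha,u)$ and $y=(\beta,u')$. By Lemma 4.3 and symmetry, they have the same orbit closure.

Suppose $v^n\cdot x\to x$ with $v^n\in\mathcal L$. A subsequence satisfies (3.1), and Corollary 3.2 i) gives
$$v^n\cdot x=\big(v^n\alpha(w_n)w_n^*,\operatorname{Ad}w_n\big)\cdot x,$$
where the group elements on the right tend to $1$ along $\omega$. So for each neighborhood $V$ of $1$ there is an open set $O\ni x$ with $O\cap\mathcal Lx\subset Vx$. As $\mathcal Lx$ is dense in the orbit closure, the hypothesis of Lemma 4.2 holds for $x$. Likewise it holds for $y$.

After a conjugation we therefore have $(\beta,u')=(\alpha^v,u^v)$ almost everywhere. The set of $g$ with $\beta_g\alpha_g^{-1}$ inner is a conull subgroup, hence all of $G$. Changing $v$ on a null set, we get $\beta=\alpha^v$ everywhere.

Now $u'(u^v)^*$ is a Borel 2-cocycle in $\mathcal U(Z)$ which equals $1$ almost everywhere. For Polish modules, Borel cochains and their almost everywhere classes give the same cohomology [Mo: Theorem 5]. So this cocycle is $\partial z$ for a Borel map $z$. Replace $v$ by $zv$. ∎

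**Corollary 4.4.** *Let $G$ be amenable.*

i) *The outer conjugacy classes of strictly outer systems on $\mathcal R$ correspond bijectively to $H^3(G,\mathbb T)$. On $\mathcal R\otimes B(\ell^2)$ they correspond to $\operatorname{Hom}(G,\mathbb R)\times H^3(G,\mathbb T)$, through the modulus and the obstruction.*

ii) *Every strictly outer cocycle action on $\mathcal R$ can be perturbed to an action. Any two strictly outer actions on $\mathcal R$ are cocycle conjugate.*

*If $G$ is not amenable, it has two strictly outer actions on $\mathcal R$ which are not outer conjugate.*

*Proof.* Cohomologous obstructions become equal after multiplying $u$ by a scalar cochain. So Theorems 4.1 and 2.3 settle type II$_\infty$, the modulus being realized by a trace scaling flow.

For $\mathcal R$, apply Theorem 4.1 to the amplified systems. After an inner correction, $\sigma$ fixes $B(\ell^2)$ pointwise. Then $v_g$ commutes with $B(\ell^2)$, so it lies in $\mathcal R$. With Theorem 2.3 and Lemma 2.1, this proves i) and ii).

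The last assertion follows as in [J2]. Consider centralizing sequences of unitaries of trace zero which are asymptotically fixed by each $\alpha_g$. Their existence is an outer conjugacy invariant, and $\delta\otimes\mathrm{id}_{\mathcal R}$ has them. For $\delta$, they would give almost invariant vectors in a multiple of the regular representation, forcing $G$ to be amenable. ∎

The *bicentralizer* of an action on $\mathcal R$ consists of the elements which commute asymptotically with every bounded net that is almost invariant uniformly on compact sets [HM]. For amenable $G$, the Rokhlin property is equivalent to faithfulness together with triviality of the bicentralizer [HM: Theorem F]. The next result thus completes the proof of their conjecture in the separable case.

**Corollary 4.5.** *An action $\alpha$ of an amenable group on $\mathcal R$ is strictly outer if and only if it is faithful and has trivial bicentralizer.*

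*Proof.* Let $\alpha$ be strictly outer, hence faithful, and let $b$ be a non-scalar unitary. Proposition 1.3 with $B=\mathbb C$ and $\xi=\zeta=1$ gives
$$D_a(1,\alpha_g)^2\le\|\lambda_gf-f\|_1,\qquad\liminf_l2D_a(b)\ge1-|\tau(b)|^2.$$
Lemma 1.4 yields a bounded sequence $x_n$ with $\inf\|[x_n,b]\|_2>0$ and $\|\alpha_g(x_n)-x_n\|_2\to0$ in measure. The convergence is uniform on compact sets, as one sees by averaging
$$\|\alpha_g(x)-x\|_2\le\|\alpha_{gh}(x)-x\|_2+\|\alpha_h(x)-x\|_2$$
over $h$ in a compact neighborhood. So $b$ is not in the bicentralizer.

Conversely, let $T$ belong to the left side of (1.1). For an almost invariant bounded net, $\pi_\alpha(x_i)-x_i\otimes1\to0$ $*$-strongly. Hence every slice $(\mathrm{id}\otimes\psi)(T)$ lies in the bicentralizer, and $T=1\otimes T_0$. The operator $T_0$ commutes with the functions $t\mapsto\tau(x\alpha_t(y))$. These generate $L^\infty(G)$ by faithfulness, so $T_0\in L^\infty(G)$. ∎

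## §5. Outer Actions of a Locally Compact Amenable Group on an AFD Factor of Type III

Let $\mathcal M$ be an AFD factor of type III, with core $\{\tilde{\mathcal M},\theta,\tau\}$ and $\tau\circ\theta_r=e^{-r}\tau$. Let $\mathcal C$ be the center of the core, and put $A=\mathcal U(\mathcal C)$. The core has the form $\mathcal P$ with $Z=\mathcal C$. We use the following facts from [CT, FT, ST].

- $\mathcal M'\cap\tilde{\mathcal M}=\mathcal C$, and every unitary $\theta$-cocycle is a coboundary.
- The canonical extension $\sigma\mapsto\tilde\sigma$ identifies $\operatorname{Aut}(\mathcal M)$ with the group of automorphisms of the core which preserve $\tau$ and commute with $\theta$.
- The modulus $\sigma\mapsto\tilde\sigma|_{\mathcal C}$ maps onto $\operatorname{Aut}_\theta(\mathcal C)$.
- Let $\operatorname{Cnt}_r(\mathcal M)$ consist of the restrictions of $\operatorname{Ad}w$, for unitaries $w\in\tilde{\mathcal M}$ normalizing $\mathcal M$. Then $w\mapsto(\theta_r(w)w^*)_r$ induces $\operatorname{Cnt}_r(\mathcal M)/\operatorname{Int}(\mathcal M)\cong H^1_\theta(\mathbb R,A)$.

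Let $\alpha$ be an outer action of $G$ on $\mathcal M$ such that $N=N(\alpha)=\alpha^{-1}(\operatorname{Cnt}_r(\mathcal M))$ is closed. Put $Q=G/N$ and $\tilde Q=Q\times\mathbb R$. Fix a Borel cross-section $\mathfrak s:Q\to G$ with $\mathfrak s(1)=1$. Choose a normalized Borel family of unitaries in the core with
$$\tilde\alpha_{\mathfrak s(p)}\tilde\alpha_{\mathfrak s(q)}=\operatorname{Ad}u(p,q)\,\tilde\alpha_{\mathfrak s(pq)}.$$
Then $\bar\alpha_{(p,r)}=\tilde\alpha_{\mathfrak s(p)}\theta_r$ and $u$ form a system of $\tilde Q$ on $\tilde{\mathcal M}$.

Following [KtT1], we attach to $\alpha$ its modulus $\mathrm m$, the class $\nu(n)$ of $\alpha_n$ for $n\in N$, and the obstruction $c$ of this system. They satisfy the following conditions.

a) $\mathrm m:Q\to\operatorname{Aut}_\theta(\mathcal C)$ is a continuous homomorphism.

b) $\nu:N\to H^1_\theta(\mathbb R,A)$ is a $G$-equivariant homomorphism with a Borel lift to cocycles.

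c) $c\in Z^3(\tilde Q,A)$ is normalized and does not depend on the $\mathbb R$-components of its last two variables. The $\theta$-cocycle $r\mapsto c(r,p,q)$ has class $\nu(\mathfrak s(p)\mathfrak s(q)\mathfrak s(pq)^{-1})$.

Changing $u$ multiplies $c$ by the coboundary of a normalized Borel map $Q^2\to A$. We write $[c]$ for the class modulo these coboundaries, and call any triple $(\mathrm m,\nu,[c])$ satisfying a)–c) a *modular datum*. The datum of $\alpha$ is unchanged by perturbation. Conjugation by $\sigma$ moves it by the modulus of $\sigma$.

**Definition 5.1.** We call $\alpha$ *admissible* if $N(\alpha)$ is closed and
$$\pi_{\alpha\circ\mathfrak s}(\mathcal M)'\cap\big(\tilde{\mathcal M}\otimes B(L^2Q)\big)=\mathcal C\otimes L^\infty(Q).\tag{5.1}$$

This does not depend on $\mathfrak s$, and it is an outer conjugacy invariant.

**Lemma 5.2.** i) *If $\alpha$ is admissible, then $\bar\alpha$ is strictly outer.*

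ii) *If $N(\alpha)$ is open, in particular if $G$ is countable, then $\alpha$ is admissible.*

iii) *Let $N\subset N(\alpha)$ be a closed normal subgroup of $G$, and let $\delta$ be a strictly outer action of $G/N$ on $\mathcal R$. Then $\alpha\otimes\delta$ is admissible on $\mathcal M\otimes\mathcal R\cong\mathcal M$, and $N(\alpha\otimes\delta)=N$.*

*Proof.* i) Let $T\in\tilde{\mathcal M}\otimes B(L^2\tilde Q)$ commute with $\pi_{\bar\alpha}(\tilde{\mathcal M})$. By (5.1),
$$T\in\mathcal C\otimes L^\infty(Q)\otimes B(L^2\mathbb R).$$
For a faithful normal state $\varphi$, the element $\pi_{\bar\alpha}(\varphi^{it})$ is the function $e^{-irt}\tilde\alpha_{\mathfrak s(p)}(\varphi^{it})$ of $(p,r)$. Its second factor commutes with $T$. So $T$ commutes with all characters of $\mathbb R$, and lies in $\mathcal C\otimes L^\infty(\tilde Q)$.

ii) Here $Q$ is discrete. Let $x\in\tilde{\mathcal M}$ be the $(p,q)$-entry of an element of the left side of (5.1). It intertwines $\alpha_{\mathfrak s(q)}$ and $\alpha_{\mathfrak s(p)}$ on $\mathcal M$. Its polar part is an intertwiner whose two supports are central, hence equal. The $\theta$-translates of this polar part are again intertwiners.

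If $x\ne0$, ergodicity of $\theta$ on $\mathcal C$ lets us patch these translates into a unitary intertwiner. Then $\alpha_{\mathfrak s(p)}\alpha_{\mathfrak s(q)}^{-1}\in\operatorname{Cnt}_r(\mathcal M)$, so $p=q$ and $x\in\mathcal C$.

iii) We have $N(\alpha\otimes\delta)=N$, since $\delta_p$ is outer for $p\ne1$. An operator commuting with $\pi_\delta(\mathcal R)$ lies in $\tilde{\mathcal M}\otimes L^\infty(G/N)$. Now use $\mathcal M'\cap\tilde{\mathcal M}=\mathcal C$. ∎

**Theorem 5.3.** *Let $\mathcal M$ be an AFD factor of type III. Let $N$ be a closed normal subgroup of $G$ such that $G/N$ is amenable.*

i) *Two admissible outer actions $\alpha,\beta$ with $N(\alpha)=N(\beta)=N$ are outer conjugate if and only if their modular data lie in the same $\operatorname{Aut}_\theta(\mathcal C)$-orbit.*

ii) *If $\mathcal M$ is of type III$_\lambda$ with $0<\lambda\le1$, they are outer conjugate if and only if their modular data are equal.*

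iii) *Every modular datum arises from an admissible outer action $\alpha$ with $N(\alpha)=N$.*

*Proof.* In $\tilde Q$ we write $p$ for $(p,0)$ and $r$ for $(1,r)$.

i) Necessity was noted above. For sufficiency, we may assume after a conjugation that the data are equal. Choose $u$ and $u'$ with the same obstruction. The systems $\bar\alpha$ and $\bar\beta$ are strictly outer, agree on $\mathcal C$, and scale $\tau$ in the same way. Theorem 4.1 gives $\Sigma\in\operatorname{Aut}_0(\tilde{\mathcal M})$ and $v$ such that $(\bar\beta,u')$ is the perturbation of $(\Sigma\bar\alpha\Sigma^{-1},\Sigma(u))$ by $v$.

Since $u(1,1)=u'(1,1)=1$, the map $r\mapsto v_r$ is a cocycle for $\Sigma\theta\Sigma^{-1}$. It is therefore a coboundary. After an inner correction of $\Sigma$, we have $v_r=1$, and $\Sigma$ commutes with $\theta$. Thus $\Sigma=\tilde\sigma$ for some $\sigma\in\operatorname{Aut}(\mathcal M)$ with trivial modulus.

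The relation between the 2-cochains, evaluated at $(p,r)$ and $(r,p)$, reads
$$v_p=v_{pr}=\theta_r(v_p).$$
So $v_p\in\mathcal M$, and $\beta_{\mathfrak s(p)}\equiv\sigma\alpha_{\mathfrak s(p)}\sigma^{-1}$ modulo $\operatorname{Int}(\mathcal M)$. For $n\in N$, both $\beta_n$ and $\sigma\alpha_n\sigma^{-1}$ have class $\nu(n)$, so they also agree modulo $\operatorname{Int}(\mathcal M)$. Since $G=N\mathfrak s(Q)$, the assertion follows.

ii) In this case $\operatorname{Aut}_\theta(\mathcal C)$ consists of the $\theta_r$. These fix $\mathrm m$ and $\nu$. They multiply $c$ by the coboundary of $(p,q)\mapsto\theta_r(u(p,q))u(p,q)^*$, so they fix $[c]$ as well.

iii) Write $\tilde{\mathcal M}=\mathcal R\otimes B(\ell^2)\otimes\mathcal C$. The action of $\tilde Q$ on $\mathcal C$ extends to an action on $\tilde{\mathcal M}$ scaling $\tau$ by $e^{-r}$. As in [KtT2: proof of Theorem 2.3], one corrects the Radon–Nikodym cocycle by a trace scaling flow. Our Theorem 2.3 then gives a system $(\gamma,U)$ of $\tilde Q$ on $\tilde{\mathcal M}\otimes\mathcal R\cong\tilde{\mathcal M}$ with obstruction $c$.

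Tensoring with a strictly outer flow, we may assume that the restriction of $\gamma$ to $\mathbb R$ is strictly outer. So is $\theta$, by Lemma 5.2 for the trivial group. By Theorem 4.1 for $\mathbb R$, we may assume that $\gamma_r=\theta_r$ and $U(r,r')=1$.

We now normalize $U$, using that $c=1$ whenever its second or third variable lies in $\mathbb R$.

1. Perturbing by $v_{pr}=U(p,r)$ makes $U(p,r)=1$.
2. The defining identity of $c$ at $(p,r,r')$ and at $(\tilde p,q,r)$ gives $U(\tilde p,r)=1$ and $U(\tilde p,qr)=U(\tilde p,q)$.
3. The identity at $(r,r',p)$ shows that $r\mapsto U(r,p)^*$ is a $\theta$-cocycle. Write $U(r,p)=\theta_r(w_p^*)w_p$, with $w_p$ Borel and $w_1=1$. Perturbing by $v_{pr}=w_p$ makes $U(r,p)=1$ and preserves the earlier normalizations.
4. The identity at $(p,r,q)$ now gives $U(pr,q)=U(p,q)$.

So $U$ is a function on $Q^2$, and $\gamma_{pr}=\gamma_p\theta_r=\theta_r\gamma_p$. Each $\gamma_p$ is therefore a canonical extension, and
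$$\theta_r(U(p,q))U(p,q)^*=c(r,p,q).$$
Choose a Borel family $\sigma_n\in\operatorname{Cnt}_r(\mathcal M)$ of class $\nu(n)$, with $\sigma_1=\mathrm{id}$. Put
$$\alpha_{n\mathfrak s(p)}=\sigma_n\circ\gamma_p|_{\mathcal M}.$$
By b) and c), this is an outer action of $G$. Tensoring with $\delta$ as in Lemma 5.2 iii) gives an admissible outer action with the prescribed datum. ∎

**Remark 5.4.** For countable $G$, every outer action is admissible and $(\nu,[c])$ is the modular obstruction of [KtT1]. For $0<\lambda<1$, it is rewritten with coefficients in $\mathbb T$ in [KtT2: Theorem 3.8]. Thus Theorem 5.3 ii) contains the classification theorem [KtT2: Theorem 4.6 ii)].

**Remark 5.5.** Admissibility cannot be omitted, even for $G=\mathbb R$. Kawahigashi constructed pointwise outer flows $\kappa$ on $\mathcal R$ with Connes spectrum zero [Kw]. Such a flow is not strictly outer, since its crossed product is not a factor. The flows $\mathrm{id}_{\mathcal M}\otimes\kappa$ and $\mathrm{id}_{\mathcal M}\otimes\delta$ both have trivial $N$ and trivial modular datum. Only the second is admissible, so they are not outer conjugate.
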